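\documentclass[reqno,11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\rg}{\mathbf{g}}
\newcommand{\rh}{\mathbf{h}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cinf}{C^{\infty}}
\newcommand{\coinf}{C_{\mathrm{c}}^{\infty}}
\newcommand{\p}{\partial}
\newcommand{\WF}{\mathrm{WF}}
\newcommand{\Kerc}{\operatorname{Ker}_{\mathrm{c}}}
\newcommand{\Ranc}{\operatorname{Ran}_{\mathrm{c}}}
\newcommand{\tr}{\operatorname{tr}_{\rg}}
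\newcommand{\dvol}{d\mathrm{vol}}
\newcommand{\spr}{\sigma_{\mathrm{pr}}}

\begin{document}

\title[Hadamard states for linearized gravity]{Hadamard states for linearized gravity\\ without conditions at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{linearized Einstein equations, Hadamard states, microlocal analysis, Killing transport}
\subjclass[2020]{81T20, 83C05, 58J40, 58J47}

\begin{abstract}
We give a short proof of the theorem of G\'erard, Molodyk and Wrochna that linearized gravity on an asymptotically flat spacetime admits Hadamard states. The proof uses the local pseudodifferential calculus and an integration along rays. It makes no use of the decay of the metric, and with a brief supplement it applies to every $4$-dimensional globally hyperbolic Einstein spacetime.
\end{abstract}

\maketitle

\section{Introduction and summary}

\subsection{Introduction}
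Linearized gravity has a natural algebra of observables on any globally hyperbolic Einstein spacetime \cite{FH,HS}. To obtain a quantum theory one also needs states on this algebra which satisfy the Hadamard condition. For scalar fields such states are produced by deforming the metric \cite{FNW} or by pseudodifferential calculus \cite{J,GW1}. The first method leaves the class of Einstein metrics. The second determines two-point functions up to smooth kernels, whereas positivity and gauge invariance have to hold exactly.

Data at null infinity yield a state on a subalgebra of observables \cite{BDM}. Wick rotation yields positivity and gauge invariance up to smooth corrections on analytic backgrounds \cite{GMuW}, and true states on de Sitter space \cite{GW3}. G\'erard \cite{G} proved the existence of Hadamard states when the Cauchy surface is compact, by fixing the gauge completely. G\'erard, Molodyk and Wrochna \cite{GMoW} extended this to asymptotically flat spacetimes. Their gauge fixing equation has to be Fredholm on $\rr^{3}$, and to achieve this they use a $\mathrm{b}$-calculus on weighted spaces and the Calder\'on projectors of a Wick-rotated model at infinity. The case of a general background is described as open in \cite{CMSS}.

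In this paper we show that the gauge fixing equation only needs a parametrix. This removes all the analysis at infinity.

\subsubsection{Linearized Einstein equations}
We use the framework of \cite{HS,G,GMoW}. Let $(M,\rg)$ be a connected $4$-dimensional globally hyperbolic spacetime of signature $(-,+,+,+)$ which is Einstein, i.e.\ $\mathbf{Ric}=\Lambda\rg$ with $\Lambda\in\rr$. Let $V_{k}$, $k=1,2$, be the bundle of complex symmetric $(0,k)$-tensors, and set
\[
Iu=u-\tfrac12(\tr u)\rg,\qquad (dw)_{ab}=\tfrac12(\nabla_{a}w_{b}+\nabla_{b}w_{a}),\qquad K=I\circ d .
\]
Note that $I^{2}=1$. The fibers of $V_{1}$ and $V_{2}$ carry the non-degenerate, indefinite Hermitian forms
\[
(w|w')=\bar w^{a}w'_{a},\qquad (u|u')=2\,\bar u^{ab}(Iu')_{ab}.
\]
We write $(\cdot|\cdot)_{M}$ for their integrals against $\dvol_{\rg}$, and ${}^{\star}$ for formal adjoints. The linearized Einstein operator $P$ satisfies $P=P^{\star}$ and $PK=0$. The operators
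\[
D_{1}=K^{\star}K,\qquad D_{2}=P+KK^{\star}
\]
equal $-\nabla^{a}\nabla_{a}$ up to terms of order zero, and $D_{2}K=KD_{1}$. Their causal propagators $G_{k}=G_{k\,\mathrm{ret}}-G_{k\,\mathrm{adv}}$ therefore satisfy $G_{k}^{\star}=-G_{k}$ and $G_{2}K=KG_{1}$.

\subsubsection{Hadamard states for linearized gravity}
The algebra of observables is the CCR $*$-algebra of the space $\Kerc K^{\star}/\Ranc P$ with the Hermitian form $\ii(\cdot|G_{2}\,\cdot)_{M}$. The subscript $\mathrm{c}$ means that the operator acts on compactly supported smooth sections. Let $\cN\subset T^{*}M$ be the set of non-zero null covectors, and $\cN^{+}$, resp.\ $\cN^{-}$, the set of those which are positive, resp.\ negative, on future directed timelike vectors. The following is \cite[Def.~1.1]{GMoW}, with Hermitian forms written as operators.

\begin{definition}\label{def}
A \emph{Hadamard state for linearized gravity} is a quasi-free state with covariances $(\cdot|\Lambda^{\pm}\cdot)_{M}$, where $\Lambda^{\pm}:\coinf(M;V_{2})\to\cD'(M;V_{2})$ are continuous and satisfy, for all $u,u'\in\Kerc K^{\star}$ and $w\in\coinf(M;V_{1})$:
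\[
\begin{array}{lll}
(1)& D_{2}\Lambda^{\pm}=\Lambda^{\pm}D_{2}=0 &\text{(field equations)},\\[1mm]
(2)& (u|\Lambda^{\pm}Kw)_{M}=0 &\text{(gauge invariance)},\\[1mm]
(3)& \Lambda^{\pm}=\Lambda^{\pm\star},\quad (u|\Lambda^{\pm}u)_{M}\geq0 &\text{(positivity)},\\[1mm]
(4)& (u|(\Lambda^{+}-\Lambda^{-})u')_{M}=\ii(u|G_{2}u')_{M}\quad &\text{(commutation relations)},\\[1mm]
(5)& \WF(\Lambda^{\pm})'\subset\cN^{\pm}\times\cN^{\pm} &\text{(Hadamard condition)}.
\end{array}
\]
\end{definition}
Since $P=D_{2}-KK^{\star}$, any pair satisfying (1)--(4) passes to the quotient and defines a quasi-free state.

\subsection{Main results}

\begin{theorem}\label{thm1}
Let $(M,\rg)$ be a $4$-dimensional Einstein spacetime with a smooth Cauchy surface diffeomorphic to $\rr^{3}$. Then linearized gravity on $(M,\rg)$ admits a Hadamard state.
\end{theorem}

The main theorem of \cite{GMoW} (Thm.~1.2 there) is the special case where $M=\rr^{4}$, $\Lambda=0$, $\{x_{0}=0\}$ is a Cauchy surface, and $\rg$ differs from the Minkowski metric by a symbol of order $-1$ in a conic neighborhood of this surface.

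The topology of the Cauchy surface is used only in Subsect.~\ref{sec-exact}. In Appendix~\ref{app} we adapt that step and obtain the general result.

\begin{theorem}\label{thm2}
Linearized gravity admits a Hadamard state on every $4$-dimensional globally hyperbolic Einstein spacetime.
\end{theorem}

\subsection{Summary of the construction}
Let $K_{\Sigma}$ be the operator induced by $K$ on Cauchy data. A known way to make covariances gauge invariant is to compose them with a projection along the range of $K_{\Sigma}$, see \cite{GW2,MS,G,GMoW}. In \cite{G,GMoW} a single projection has to annihilate this range exactly, produce positivity and preserve the Hadamard condition. We divide these tasks between two operators, each of which is easy to construct.

\subsubsection{Gauge fixing modulo smoothing operators}
We first impose G\'erard's microlocal TT-synchronous gauge \cite{G}, but only modulo smoothing operators. On constrained data, the charge then becomes a difference of two squares plus a smooth kernel. By a lemma of Fewster and Strohmaier \cite{FS}, this kernel is itself a difference of two positive smooth kernels. We obtain Cauchy surface covariances $\mu^{\pm}$ with all the required properties, except that $\mu^{\pm}K_{\Sigma}$ is smoothing instead of zero.

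\subsubsection{Exact gauge fixing}
Next we take a left inverse $L$ of $K_{\Sigma}$ on compactly supported data and compose $\mu^{\pm}$ on both sides with $\Pi=1-K_{\Sigma}L$. Our main observation is that
\[
\mu^{\pm}\Pi=\mu^{\pm}-(\mu^{\pm}K_{\Sigma})L
\]
differs from $\mu^{\pm}$ by a smooth kernel as soon as the transpose of $L$ preserves smoothness. Thus $L$ need not be pseudodifferential or respect the sign of the frequency, and no estimate on it is required. We obtain $L$ by integrating the Killing transport equations \cite{Ko,Ge} along rays coming from infinity. Inverting an overdetermined operator by integration along curves is a classical idea; see \cite{IMOT} for a general theory.

\subsection{Notation and standard facts}\label{sec-not}
We denote by $\Psi^{m}(X)$ the properly supported classical pseudodifferential operators of order $m$ between vector bundles over a manifold $X$, and by $\Psi(X)$ those of any order. No uniformity at infinity is assumed. Elliptic operators have parametrices in this class, and asymptotic sums exist in it \cite[Sect.~18.1]{H}. A \emph{tangential operator} on $\rr_{t}\times\Sigma$ is a smooth family $b(t)\in\Psi^{m}(\Sigma)$ whose kernels are supported in a fixed proper subset of $\Sigma\times\Sigma$. Covectors on $\rr\times\Sigma$ are written $\tau dt+\xi$, and $o$ is the zero section.

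An operator is \emph{smoothing} if its kernel is smooth. We write $\equiv$ for equality of distributions modulo smooth sections, and of operators modulo smoothing operators. By the closed graph theorem, a continuous operator $\cE'\to\cD'$ with range in $\cinf$ is smoothing. We also use the following general results.

\begin{itemize}
\item[(F1)] A globally hyperbolic spacetime is isometric to $(\rr\times\Sigma,-N^{2}dt^{2}+\rh_{t})$, where $N>0$ is smooth, $\p_{t}$ is future directed and the level sets of $t$ are spacelike Cauchy surfaces \cite{BS}. Every smooth Cauchy surface is diffeomorphic to $\Sigma$.

\item[(F2)] The Cauchy problem for $D_{k}$ is well posed, with finite propagation speed, for smooth data and by duality for distributional data. The smooth solutions with compactly supported Cauchy data are exactly the $G_{k}u$ with $u\in\coinf(M;V_{k})$ \cite[Chap.~3]{BGP}.

\item[(F3)] $\WF(G_{k})'\subset(\cN^{+}\times\cN^{+})\cup(\cN^{-}\times\cN^{-})$. See \cite[Sect.~6.5]{DH}, and \cite[Thm.~1.1]{F} for vector bundles.

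\item[(F4)] If $b$ is tangential and the microsupport of $A\in\Psi(\rr\times\Sigma)$ does not meet $\{\xi=0\}$, then $bA\in\Psi(\rr\times\Sigma)$. The orders add and the principal symbols multiply \cite[Thm.~18.1.35]{H}.

\item[(F5)] If no point of $\WF(S_{1})'$ or $\WF(S_{2})'$ has a zero covector as one of its two components, and the supports allow the composition, then $\WF(S_{1}S_{2})'\subset\WF(S_{1})'\circ\WF(S_{2})'$ \cite[Thm.~8.2.14]{H}.
\end{itemize}

\section{Linearized gravity on a Cauchy surface}

\subsection{Reduction of $D_{k}$}
We fix a splitting as in (F1) and identify $\Sigma$ with $\{t=0\}$. Then
\[
\cN^{\pm}=\{\tau=\pm\epsilon,\ \xi\neq0\},\qquad \epsilon=N(\xi\cdot\rh_{t}^{-1}\xi)^{1/2}.
\]
We identify the fibers of $V_{k}$ over $(t,x)$ and $(0,x)$ by parallel transport along $\p_{t}$. Then $\nabla_{\p_{t}}=\p_{t}$, and the fiber forms do not depend on $t$.

Let $d\sigma$ be the density $N^{-1}\dvol_{\rh_{0}}$ on $\Sigma$, and let $(\cdot|\cdot)_{\Sigma}$ be the integral of the fiber form against $d\sigma$. On $\Sigma$, adjoints ${}^{\star}$ and the notation $S\geq 0$ refer to this form. Define $m>0$ by $\dvol_{\rg}=N^{2}m^{2}dt\,d\sigma$, so that $m=1$ on $\Sigma$. Up to terms without $t$-derivatives, $D_{k}$ equals $N^{-2}m^{-2}\p_{t}\,m^{2}\p_{t}$. Hence
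\begin{equation}\label{e-red}
mN^{2}D_{k}m^{-1}=\p_{t}^{2}+a_{k}(t),
\end{equation}
where $a_{k}(t)$ is a differential operator on $\Sigma$ with scalar principal symbol $\epsilon^{2}$. The left hand side is formally self-adjoint for $dt\,d\sigma$, so $a_{k}(t)=a_{k}(t)^{\star}$.

\subsection{Cauchy data and charge}
Cauchy data are sections of $V_{k}\otimes\cc^{2}$ over $\Sigma$. We set
\[
\varrho_{k}u=\begin{pmatrix}u|_{\Sigma}\\ \ii^{-1}\p_{t}(mu)|_{\Sigma}\end{pmatrix},\qquad q=\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\]
The trace $\varrho_{k}u$ is also defined for distributions with $\WF(u)\subset\cN$, which are smooth in $t$ with values in $\cD'(\Sigma)$. Green's formula for \eqref{e-red} gives the usual identity
\begin{equation}\label{e-green}
\ii(u|G_{k}u')_{M}=(\varrho_{k}G_{k}u\,|\,q\,\varrho_{k}G_{k}u')_{\Sigma},\qquad u,u'\in\coinf(M;V_{k}).
\end{equation}
Using \eqref{e-red} to eliminate $\p_{t}^{2}w$, we can write
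\begin{equation}\label{e-KS}
\varrho_{2}Kw=K_{\Sigma}\varrho_{1}w+K'(D_{1}w)|_{\Sigma},
\end{equation}
where $K_{\Sigma}$ and $K'$ are differential operators on $\Sigma$. In particular
\begin{equation}\label{e-KG}
\varrho_{2}G_{2}K=K_{\Sigma}\varrho_{1}G_{1}.
\end{equation}

\begin{lemma}\label{lem-charge}
Let $u,u'\in\Kerc K^{\star}$. If $f=\varrho_{2}G_{2}u$ and $f'=\varrho_{2}G_{2}u'$ modulo $\Ranc K_{\Sigma}$, then $(f|qf')_{\Sigma}=\ii(u|G_{2}u')_{M}$.
\end{lemma}
\begin{proof}
By (F2) and \eqref{e-KG} we have $f=\varrho_{2}G_{2}(u+Kw)$ and $f'=\varrho_{2}G_{2}(u'+Kw')$ with $w,w'\in\coinf(M;V_{1})$. The claim follows from \eqref{e-green}, since
\[
(u+Kw|G_{2}Kw')_{M}=(D_{1}w|G_{1}w')_{M}=0,\qquad (Kw|G_{2}u')_{M}=-(G_{1}w|K^{\star}u')_{M}=0.\qedhere
\]
\end{proof}

\section{Hadamard projectors}
The material of this section is well known, see \cite{J,GW1} for scalar fields and \cite{GMuW,G,GMoW} for tensors. We need it only modulo smoothing operators, and we include the proofs. We often omit the index $k$.

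\subsection{Factorization}

\begin{lemma}\label{lem-fact}
There exist tangential operators $b^{\pm}$ of order $1$, with scalar principal symbols $\pm\epsilon$ and $b^{-}=-b^{+\star}$, such that
\begin{equation}\label{e-fact}
\p_{t}^{2}+a=(\p_{t}+\ii b^{\pm})(\p_{t}-\ii b^{\pm})
\end{equation}
modulo tangential operators of order $-\infty$.
\end{lemma}
\begin{proof}
We have $(\p_{t}+\ii b)(\p_{t}-\ii b)=\p_{t}^{2}+a+r$ with $r=b^{2}-\ii(\p_{t}b)-a$. If $\spr(b)=\epsilon$, then $r$ has order $1$. If $r$ has order $1-n$ with $n\geq0$, subtract from $b$ an operator of order $-n$ with principal symbol $\spr(r)/2\epsilon$. Since $\epsilon$ is scalar, the new $r$ has order $-n$. Asymptotic summation gives $b^{+}$. The adjoint of \eqref{e-fact} for $b^{+}$ is \eqref{e-fact} for $b^{-}=-b^{+\star}$.
\end{proof}

In formulas on $\Sigma$ we write $b^{\pm}$ for $b^{\pm}(0)$. The operator $\beta=b^{+}-b^{-}=\beta^{\star}$ has principal symbol $2\epsilon$, hence a parametrix $\beta^{(-1)}$. We set
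\[
j^{\pm}v=\begin{pmatrix}v\\ b^{\pm}v\end{pmatrix},\qquad p^{\pm}\begin{pmatrix}f_{0}\\ f_{1}\end{pmatrix}=\pm\beta^{(-1)}(f_{1}-b^{\mp}f_{0}),\qquad c^{\pm}=j^{\pm}p^{\pm}.
\]
Matrix multiplication gives
\begin{equation}\label{e-alg}
c^{+}+c^{-}\equiv1,\qquad p^{\pm}j^{\pm}\equiv1,\qquad p^{\mp}j^{\pm}=0,
\end{equation}
as well as $j^{\pm\star}qj^{\pm}=\pm\beta$ and $j^{\mp\star}qj^{\pm}=0$. Consequently
\begin{equation}\label{e-q}
q\equiv p^{+\star}\beta p^{+}-p^{-\star}\beta p^{-}.
\end{equation}

\subsection{Microlocal properties}
Fix $A^{\pm}\in\Psi^{0}(M)$, acting on sections of $V_{k}$, microlocally equal to $1$ near $\cN^{\pm}$ and with microsupport in $\{\pm\tau>0,\ \xi\neq0\}$. If $\WF(u)\subset\cN$ and $Q$ is a differential operator, then
\begin{equation}\label{e-A}
u\equiv A^{+}u+A^{-}u,\qquad \WF(A^{\pm}u)\subset\cN^{\pm},\qquad QA^{\pm}u\equiv A^{\pm}Qu .
\end{equation}

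\begin{lemma}\label{lem-split}
If $u\in\cD'(M;V_{k})$ and $Du=0$, then $c^{\pm}\varrho u\equiv\varrho A^{\pm}u$.
\end{lemma}
\begin{proof}
We have $\WF(u)\subset\cN$. Let $u^{\pm}=A^{\pm}u$, so that $Du^{\pm}\equiv0$ by \eqref{e-A}. On distributions with wavefront set in $\cN^{\pm}$, a tangential operator $b$ agrees modulo smooth sections with $bA^{\pm}$, which is pseudodifferential by (F4). Hence $z=(\p_{t}-\ii b^{\pm})(mu^{\pm})$ has wavefront set in $\cN^{\pm}$, and $(\p_{t}+\ii b^{\pm})A^{\pm}z\equiv0$ by \eqref{e-red} and \eqref{e-fact}. On $\cN^{\pm}$ the operator $(\p_{t}+\ii b^{\pm})A^{\pm}$ has principal symbol $\pm2\ii\epsilon\neq0$, so $z$ is smooth.

At $t=0$ this says that $\varrho u^{\pm}\equiv j^{\pm}v^{\pm}$ for $v^{\pm}=u^{\pm}|_{\Sigma}$. Thus $\varrho u\equiv j^{+}v^{+}+j^{-}v^{-}$, and \eqref{e-alg} gives $c^{\pm}\varrho u\equiv j^{\pm}v^{\pm}\equiv\varrho u^{\pm}$.
\end{proof}

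\begin{proposition}\label{prop-had}\leavevmode
\begin{enumerate}
\item $\WF(\varrho G)'\subset(T^{*}\Sigma\setminus o)\times\cN$ and $\WF(p^{\pm}\varrho G)'\subset(T^{*}\Sigma\setminus o)\times\cN^{\pm}$.
\item There exist $\kappa^{\pm}\in\Psi^{1}(\Sigma)$ such that
\[
K_{\Sigma}j_{1}^{\pm}\equiv j_{2}^{\pm}\kappa^{\pm},\qquad p_{2}^{\pm}K_{\Sigma}\equiv\kappa^{\pm}p_{1}^{\pm}.
\]
Their principal symbols are $w\mapsto\ii I(\zeta^{\pm}\otimes_{\mathrm{s}}w)$, where $\zeta^{\pm}=\pm\epsilon\,dt+\xi\in\cN^{\pm}$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Apply Lemma~\ref{lem-split} to $Gu$ with $u\in\cE'(M;V_{k})$ and take the first component. This shows that $p^{\pm}\varrho G$ equals $u\mapsto(A^{\pm}Gu)|_{\Sigma}$ modulo a smoothing operator. By (F3) and (F5) we have $\WF(A^{\pm}G)'\subset\cN^{\pm}\times\cN^{\pm}$. Since $\xi\neq0$ on $\cN$, both inclusions follow by restricting kernels to $\Sigma\times M$ \cite[Thm.~8.2.4]{H}.

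(2) Let $\varphi\in\cE'(\Sigma;V_{1}\otimes\cc^{2})$ and let $w$ solve $D_{1}w=0$, $\varrho_{1}w=\varphi$. Then $D_{2}Kw=0$ and $D_{1}A^{\pm}w\equiv0$. By Lemma~\ref{lem-split}, \eqref{e-KS} and \eqref{e-A},
\[
K_{\Sigma}c_{1}^{\pm}\varphi\equiv K_{\Sigma}\varrho_{1}A^{\pm}w\equiv\varrho_{2}KA^{\pm}w\equiv\varrho_{2}A^{\pm}Kw\equiv c_{2}^{\pm}K_{\Sigma}\varphi .
\]
So $K_{\Sigma}c_{1}^{\pm}\equiv c_{2}^{\pm}K_{\Sigma}$. Let $\kappa^{\pm}$ be the first component of $K_{\Sigma}j_{1}^{\pm}$. The first component of the last relation reads $\kappa^{\pm}p_{1}^{\pm}\equiv p_{2}^{\pm}K_{\Sigma}$. Therefore $K_{\Sigma}j_{1}^{\pm}\equiv j_{2}^{\pm}p_{2}^{\pm}K_{\Sigma}j_{1}^{\pm}\equiv j_{2}^{\pm}\kappa^{\pm}$.

Finally $\kappa^{\pm}v=(Kw)|_{\Sigma}$ when $\varrho_{1}w=j_{1}^{\pm}v$. Hence $\kappa^{\pm}$ has order $1$, and its principal symbol is that of $K$ evaluated at $\tau=\pm\epsilon$.
\end{proof}

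\section{Gauge fixing}

\subsection{Gauge fixing modulo smoothing operators}
Following \cite{G}, we consider the bundle map over $\Sigma$
\[
\ell:V_{2}\to\cc\oplus\cc T^{*}\Sigma,\qquad \ell v=\big(\tr v,\ v(e_{0},\cdot)|_{T\Sigma}\big),\qquad e_{0}=N^{-1}\p_{t}.
\]
It is surjective, so $W=\operatorname{Ker}\ell$ is a subbundle. In an orthonormal frame $(e_{0},\dots,e_{3})$,
\[
(v|v)=2|v_{00}|^{2}+2\sum_{i,j\geq1}|v_{ij}|^{2},\qquad v\in W.
\]
Thus the fiber form is \emph{positive definite} on $W$. Let $\pi=\pi^{\star}$ be the orthogonal projection onto $W$.

\begin{proposition}\label{prop-approx}
There exist $Y,X^{\pm}\in\Psi(\Sigma)$, with $X^{\pm}$ mapping sections of $V_{2}\otimes\cc^{2}$ to sections of $W$, such that for $T=1-K_{\Sigma}Y$:
\begin{enumerate}
\item $T^{\star}qT\equiv X^{+\star}X^{+}-X^{-\star}X^{-}$,
\item $X^{\pm}K_{\Sigma}\equiv0$,
\item $\WF(X^{\pm}\varrho_{2}G_{2})'\subset(T^{*}\Sigma\setminus o)\times\cN^{\pm}$.
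\end{enumerate}
\end{proposition}
\begin{proof}
We first check that $\ell\kappa^{\pm}$, which acts between bundles of rank $4$, is elliptic. In the frame above write $\zeta^{\pm}=(\zeta_{0},\vec\zeta\,)$, so that $\zeta_{0}^{2}=|\vec\zeta\,|^{2}\neq0$. The equation $\ell I(\zeta^{\pm}\otimes_{\mathrm{s}}w)=0$ reads
\[
\zeta_{0}w_{0}-\vec\zeta\cdot\vec w=0,\qquad \zeta_{0}\vec w+w_{0}\vec\zeta=0 .
\]
Substituting the second equation into the first gives $2\zeta_{0}w_{0}=0$, hence $w=0$.

Let $e^{\pm}$ be a parametrix of $\ell\kappa^{\pm}$ and set
\[
Y=\sum_{\pm}j_{1}^{\pm}e^{\pm}\ell p_{2}^{\pm},\qquad \theta^{\pm}=1-\kappa^{\pm}e^{\pm}\ell .
\]
Then $\theta^{\pm}\kappa^{\pm}\equiv0$ and $\ell\theta^{\pm}\equiv0$. Since $1-\pi$ factors through $\ell$, we have $\theta^{\pm}\equiv\pi\theta^{\pm}$. By Prop.~\ref{prop-had}~(2) and \eqref{e-alg},
\begin{equation}\label{e-pT}
p_{2}^{\pm}T\equiv\theta^{\pm}p_{2}^{\pm}\equiv\pi\theta^{\pm}p_{2}^{\pm}.
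\end{equation}

On sections of $W$, the operator $\beta_{W}=\pi\beta_{2}\pi$ is formally self-adjoint with principal symbol $2\epsilon$. Hence $\beta_{W}\equiv B^{2}$ for some $B=B^{\star}\in\Psi^{1/2}(\Sigma)$ acting on sections of $W$. Indeed, start with $\spr(B)=(2\epsilon)^{1/2}$. If $r=B^{2}-\beta_{W}$ has order $-n\leq0$, subtracting from $B$ a self-adjoint operator with principal symbol $\frac12(2\epsilon)^{-1/2}\spr(r)$ lowers the order of $r$ by one. We conclude by asymptotic summation.

We set $X^{\pm}=B\pi\theta^{\pm}p_{2}^{\pm}$. Then (1) follows from \eqref{e-q} and \eqref{e-pT}. Next $X^{\pm}K_{\Sigma}\equiv B\pi\theta^{\pm}\kappa^{\pm}p_{1}^{\pm}\equiv0$, which is (2). Finally (3) follows from Prop.~\ref{prop-had}~(1) and (F5).
\end{proof}

\subsection{Exact gauge fixing}\label{sec-exact}
We call an operator $L$ between sections of bundles over $\Sigma$ \emph{admissible} if it is continuous from $\coinf$ to $\coinf$ and its transpose is continuous from $\cinf$ to $\cinf$. Elements of $\Psi(\Sigma)$ are admissible, and so are sums and products of admissible operators. If $L$ is admissible and $S$ is smoothing, then $SL$ and $L^{\star}S$ are smoothing. Indeed, their kernels are obtained by applying a continuous operator on $\cinf$ in one variable of the kernel of $S$.

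\begin{lemma}\label{lem-ray}
Let $\nabla^{E}$ be a connection on a vector bundle $E$ over $\rr^{3}$. There exists an admissible operator $H$ such that $H\nabla^{E}=1$ on $\coinf(\rr^{3};E)$.
\end{lemma}
\begin{proof}
Choose points $y_{1}\neq y_{2}$ and smooth functions $\chi_{1},\chi_{2}$ with $\chi_{1}+\chi_{2}=1$ and $\chi_{i}=0$ near $y_{i}$. Let $(r,\omega)$ be polar coordinates centered at $y_{i}$. We identify the fibers of $E$ along each ray by parallel transport, so that $\nabla^{E}_{\p_{r}}=\p_{r}$. For an $E$-valued $1$-form $\alpha$ we set
\begin{equation}\label{e-H}
(H_{i}\alpha)(r,\omega)=-\chi_{i}(r,\omega)\int_{r}^{\infty}\alpha(\p_{r})(r',\omega)\,dr'.
\end{equation}
Then $H_{i}\nabla^{E}=\chi_{i}$ on $\coinf$. If $\alpha$ is smooth and supported in a ball centered at $y_{i}$, so is $H_{i}\alpha$. Thus $H_{i}$ is continuous on $\coinf$. With respect to the density $dr\,d\omega$, its transpose is
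\[
\psi\mapsto-\Big(\int_{0}^{r}(\chi_{i}\psi)(r',\omega)\,dr'\Big)\otimes\p_{r}.
\]
This expression vanishes in a fixed neighborhood of $y_{i}$, so it defines a continuous operator on $\cinf$. We take $H=H_{1}+H_{2}$.
\end{proof}

\begin{proposition}\label{prop-exact}
Assume that $\Sigma$ is diffeomorphic to $\rr^{3}$. There exists an admissible operator $L$ such that $\Pi=1-K_{\Sigma}L$ satisfies $\Pi K_{\Sigma}=0$ on $\coinf(\Sigma;V_{1}\otimes\cc^{2})$.
\end{proposition}
\begin{proof}
Let $w\in\cinf(M;V_{1})$ and $v=dw=IKw$. Expanding the left hand side, we find
\begin{equation}\label{e-kill}
\nabla_{a}v_{bc}+\nabla_{b}v_{ac}-\nabla_{c}v_{ab}=\nabla_{a}\nabla_{b}w_{c}+(\mathcal{R}w)_{abc},
\end{equation}
where
\[
(\mathcal{R}w)_{abc}=\tfrac12\big([\nabla_{b},\nabla_{a}]w_{c}+[\nabla_{a},\nabla_{c}]w_{b}+[\nabla_{b},\nabla_{c}]w_{a}\big)
\]
is a curvature term, of order zero in $w$. On the bundle $E=(V_{1}\oplus V_{1}^{\otimes2})|_{\Sigma}$ we define the Killing transport connection
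\[
\nabla^{E}_{a}(w_{b},F_{bc})=\big(\nabla_{a}w_{b}-F_{ab},\ \nabla_{a}F_{bc}+(\mathcal{R}w)_{abc}\big),
\]
where the index $a$ is tangent to $\Sigma$. Let $Jw=(w,\nabla w)|_{\Sigma}$. The first component of $\nabla^{E}Jw$ vanishes. The second is given by \eqref{e-kill}, so it depends only on the first derivatives of $Kw$ at $\Sigma$. Hence there are a differential operator $Z$ on $\Sigma$ and a bundle map $\Theta$ such that
\begin{equation}\label{e-Z}
\nabla^{E}Jw=Z\varrho_{2}Kw,\qquad \varrho_{1}w=\Theta Jw .
\end{equation}
We set $L=\Theta HZ$, with $H$ as in Lemma~\ref{lem-ray}. Let $\varphi\in\coinf(\Sigma;V_{1}\otimes\cc^{2})$ and let $w$ solve $D_{1}w=0$, $\varrho_{1}w=\varphi$. Then $Jw$ has compact support, and
\[
LK_{\Sigma}\varphi=\Theta H\nabla^{E}Jw=\Theta Jw=\varphi .
\]
Therefore $\Pi K_{\Sigma}=0$.
\end{proof}

\section{Hadamard states}\label{sec-states}

\subsection{Splitting of smooth kernels}
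The next lemma is a case of the domination lemma of Fewster and Strohmaier \cite[Sect.~2]{FS}. We give an elementary proof.

\begin{lemma}\label{lem-dom}
Let $s=s^{\star}$ be a properly supported smoothing operator on sections of $V_{2}\otimes\cc^{2}$ over $\Sigma$. Then $s=s^{+}-s^{-}$, where $s^{\pm}=s^{\pm\star}\geq0$ are smoothing.
\end{lemma}
\begin{proof}
Take a locally finite partition of unity $\sum_{i}\chi_{i}^{2}=1$, where $\chi_{i}$ has compact support in a coordinate cube $]-\pi,\pi[^{3}$ over which the bundle has a frame $(\mathbf{e}_{l})$. For $\nu=(i,l,n)$ with $n\in\mathbb{Z}^{3}$, let $f_{\nu}$ be the $n$-th Fourier coefficient of the $l$-th component of $\chi_{i}f$. For $f\in\coinf$ we have $f=\sum_{\nu}f_{\nu}\phi_{\nu}$, where $\phi_{\nu}=\chi_{i}\mathrm{e}^{\ii n\cdot x}\mathbf{e}_{l}$.

Let $s_{\nu\nu'}=(\phi_{\nu}|s\phi_{\nu'})_{\Sigma}$. For fixed $i$, these numbers vanish for all but finitely many $i'$ and decrease rapidly in $(n,n')$. So $d_{\nu}=\sum_{\nu'}|s_{\nu\nu'}|$ decreases rapidly in $n$, and
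\[
(f|s^{+}f)_{\Sigma}=\sum_{\nu}d_{\nu}|f_{\nu}|^{2}
\]
defines a smoothing operator $s^{+}\geq0$. Since $|s_{\nu\nu'}|=|s_{\nu'\nu}|$,
\[
(f|sf)_{\Sigma}\leq\sum_{\nu,\nu'}|s_{\nu\nu'}|\,\frac{|f_{\nu}|^{2}+|f_{\nu'}|^{2}}{2}=(f|s^{+}f)_{\Sigma}.
\]
Hence $s^{-}=s^{+}-s\geq0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm1}}
By Prop.~\ref{prop-approx}~(1) and Lemma~\ref{lem-dom}, there are smoothing operators $s^{\pm}\geq0$ such that we have the exact identity
\begin{equation}\label{e-mu}
T^{\star}qT=\mu^{+}-\mu^{-},\qquad \mu^{\pm}=X^{\pm\star}X^{\pm}+s^{\pm}.
\end{equation}
We have $\mu^{\pm}=\mu^{\pm\star}\geq0$, because $X^{\pm}$ takes values in sections of $W$. With $\Pi$ as in Prop.~\ref{prop-exact}, we define
\[
\lambda^{\pm}=\Pi^{\star}\mu^{\pm}\Pi,\qquad \Lambda^{\pm}=(\varrho_{2}G_{2})^{\star}\lambda^{\pm}(\varrho_{2}G_{2}).
\]
Both $\varrho_{2}G_{2}$ and $\Pi$ are continuous from $\coinf$ to $\coinf$, so $\Lambda^{\pm}$ are well defined and continuous. We check the conditions of Def.~\ref{def}.

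Condition (1) follows from $G_{2}D_{2}=0$. Condition (2) follows from \eqref{e-KG} and $\Pi K_{\Sigma}=0$. Condition (3) follows from $\mu^{\pm}=\mu^{\pm\star}\geq0$.

For (4), let $u,u'\in\Kerc K^{\star}$ and set $f=T\Pi\varrho_{2}G_{2}u$, $f'=T\Pi\varrho_{2}G_{2}u'$. The operators $\Pi=1-K_{\Sigma}L$ and $T=1-K_{\Sigma}Y$ change compactly supported data only by elements of $\Ranc K_{\Sigma}$. By \eqref{e-mu} and Lemma~\ref{lem-charge},
\[
(u|(\Lambda^{+}-\Lambda^{-})u')_{M}=(f|qf')_{\Sigma}=\ii(u|G_{2}u')_{M}.
\]

It remains to prove (5). By Prop.~\ref{prop-approx}~(2), $\mu^{\pm}K_{\Sigma}$ is smoothing. Since $L$ and $\Pi$ are admissible, the operator
\[
\lambda^{\pm}-\mu^{\pm}=-\Pi^{\star}(\mu^{\pm}K_{\Sigma})L-L^{\star}(\mu^{\pm}K_{\Sigma})^{\star}
\]
is smoothing as well. Hence $\lambda^{\pm}=X^{\pm\star}X^{\pm}+S^{\pm}$ with $S^{\pm}$ smoothing, and
\[
\Lambda^{\pm}=(X^{\pm}\varrho_{2}G_{2})^{\star}(X^{\pm}\varrho_{2}G_{2})+(\varrho_{2}G_{2})^{\star}S^{\pm}(\varrho_{2}G_{2}).
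\]
When the spacetime variables range over a compact set, finite propagation speed confines all integrations over $\Sigma$ to a compact set. We can therefore apply (F5). By Prop.~\ref{prop-had}~(1) the second term is smoothing. By Prop.~\ref{prop-approx}~(3) the first has primed wavefront set in $\cN^{\pm}\times\cN^{\pm}$. This completes the proof. \qed

\begin{remark}
The construction in \cite{GMoW} also gives bounds on the covariances in weighted Sobolev spaces. Such bounds are not part of Def.~\ref{def} or of the existence theorem, and our argument does not provide them.
\end{remark}

\appendix
\section{Arbitrary Cauchy surfaces}\label{app}
The hypothesis $\Sigma\simeq\rr^{3}$ entered only through the use of Lemma~\ref{lem-ray} in Prop.~\ref{prop-exact}. To prove Theorem~\ref{thm2}, it suffices to establish that proposition for any connected $\Sigma$.

\subsection{Non-compact Cauchy surfaces}
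We show that Lemma~\ref{lem-ray} holds on $\Sigma$. Choose an exhaustion by compact sets $\emptyset=C_{0}=C_{1}\subset C_{2}\subset\cdots$, with $C_{n}\subset\operatorname{int}C_{n+1}$, such that no component of $\Sigma\setminus C_{n}$ is relatively compact. To obtain $C_{n}$, take a large compact smooth domain and add to it the finitely many relatively compact components of its complement.

Call \emph{tube} the image of a proper embedding of $[0,\infty[_{r}\times\mathbb{D}_{\omega}$ into $\Sigma$, where $\mathbb{D}$ is the closed $2$-disc. Each $x\notin C_{n}$ is an interior point of a tube disjoint from $C_{n}$. Indeed, $x$ can be joined within $\Sigma\setminus C_{n}$ to a point outside $C_{n+1}$. That point can be joined within $\Sigma\setminus C_{n+1}$ to a point outside $C_{n+2}$, and so on. This gives a proper path, which by general position in dimension $3$ can be taken smooth and embedded. We prolong it slightly beyond $x$ and take a thin closed tubular neighborhood.

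For each $n\geq0$, cover the compact set $C_{n+2}\setminus\operatorname{int}C_{n+1}$ by the interiors of finitely many tubes disjoint from $C_{n}$. Altogether we obtain a locally finite family of tubes $\mathcal{T}_{i}$, and a partition of unity $\chi_{i}\in\coinf(\operatorname{int}\mathcal{T}_{i})$. Define $H_{i}$ by \eqref{e-H} in the coordinates of $\mathcal{T}_{i}$, and let $H=\sum_{i}H_{i}$.

Since the embeddings are proper, $H_{i}\nabla^{E}=\chi_{i}$ on $\coinf$, so $H\nabla^{E}=1$. A compact set meets only finitely many tubes and each $\chi_{i}$ has compact support, so $H$ is continuous on $\coinf$. The transpose of $H_{i}$ is given by the same formula as before. Its values are smooth and supported in a closed subset of $\Sigma$ contained in $\operatorname{int}\mathcal{T}_{i}$. The sum of these transposes is locally finite, hence continuous on $\cinf$. Thus $H$ is admissible, and the proof of Prop.~\ref{prop-exact} applies unchanged.

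\subsection{Compact Cauchy surfaces}
In this case Theorem~\ref{thm2} is due to G\'erard \cite{G}, and we recover it as follows. For auxiliary positive definite metrics, $\Delta=\nabla^{E*}\nabla^{E}$ is elliptic and self-adjoint. Let $\Delta^{-1}\in\Psi^{-2}(\Sigma)$ be its partial inverse and $H=\Delta^{-1}\nabla^{E*}$. Then $1-H\nabla^{E}$ has finite rank. By \eqref{e-Z}, so does $1-L_{0}K_{\Sigma}$ for $L_{0}=\Theta HZ$.

Let $\Pi_{0}=1-K_{\Sigma}L_{0}$. The range of $\Pi_{0}K_{\Sigma}=K_{\Sigma}(1-L_{0}K_{\Sigma})$ has a finite basis $K_{\Sigma}\varphi_{1},\dots,K_{\Sigma}\varphi_{n}$ with $\varphi_{i}$ smooth. Choose smooth sections $\psi_{i}$ with $(\psi_{i}|K_{\Sigma}\varphi_{j})_{\Sigma}=\delta_{ij}$, and set $R=\sum_{i}\varphi_{i}(\psi_{i}|\cdot)_{\Sigma}$. Then $1-K_{\Sigma}R$ vanishes on this range. The operator $L=L_{0}+R\Pi_{0}$ is admissible, and
\[
\Pi=1-K_{\Sigma}L=(1-K_{\Sigma}R)\Pi_{0}
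\]
satisfies $\Pi K_{\Sigma}=0$. This completes the proof of Theorem~\ref{thm2}. \qed

\end{document}
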